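\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notat}[thm]{Notation}
\newtheorem{setup}[thm]{Setup}
\newtheorem{sit}[thm]{Situation}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\Lie}{Lie}

\title{Very Free Surfaces and Rational Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Jong and Starr proposed that a rationally simply connected variety over the function field of a surface has a rational point whenever its elementary obstruction vanishes. We prove this for varieties on which a general quadrilateral of rational curves, taken from suitable families defined over the ground field, bounds a rational surface. The Picard number is arbitrary, no lines are required, and nothing is assumed about the degenerate fibers. We also deduce the quadrilateral condition from the usual hypotheses on chains of lines and very twisting surfaces. This removes the assumptions on the total space from the theorem of de Jong, He and Starr.
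\end{abstract}

\maketitle

\section{Introduction}

All fields have characteristic zero. Sections~\ref{sec_paths} and~\ref{sec_geom} are devoted to the following situation.

\begin{setup}\label{setup}
Let $X$ be a smooth, projective, geometrically rationally connected variety over a field $K$, and put $\bar X=X_{\bar K}$. Let $T$ be the torus with character group $\Pic\bar X$ and let $Y\to\bar X$ be the universal torsor. The bundle $E=T_Y/T$ is an extension of $T_{\bar X}$ by $\Lie T\otimes\OO$. Call a map $n:\PP^1\to\bar X$ \emph{ample} if $n^*E$ is ample.

Give $\PP^1\times\PP^1$ coordinates $(t,s)$, and let $\square$ be the union of the four lines $t=0,1$ and $s=0,1$. A \emph{quadrilateral} is a morphism $\square\to\bar X$ with ample sides, such that the pullback of every line bundle extends to $\PP^1\times\PP^1$. Suppose we have an irreducible family of rational maps $f:\PP^1\times\PP^1\dashrightarrow\bar X$, regular along $\square$, whose restrictions to $\square$ are quadrilaterals. Let $N_X$ and $M_X$ be the components of the space of ample maps containing the sides $f(\cdot,0)$ and $f(0,\cdot)$. We assume:
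\begin{itemize}
\item (Hypothesis A) The maps $f|_\square$ dominate a component of the space of quadrilaterals.
\item (Hypothesis B) The components $N_X$ and $M_X$ are stable under $\mathrm{Gal}(\bar K/K)$.
\item (Hypothesis C) For general $x\in\bar X$, the variety $\{n\in N_X: n(0)=x\}$ is irreducible.
\end{itemize}
\end{setup}

\begin{defn}
Such a family is a \emph{very free family of surfaces} on $X$.
\end{defn}

\begin{rmk}\label{rmk_tangent}
Rational connectedness says that a general pair of points bounds a rational curve, and Hypothesis A is the same statement one dimension higher. In Picard number one, ample curves are just very free curves. Quadrilaterals are the maps which lift to a twist of $Y$ by a $T$-torsor on $\PP^1\times\PP^1$. As $H^1(\square,f^*E)=0$, they form a smooth space with tangent space $H^0(\square,f^*E)/\Lie T$. So a single morphism $f$ with ample sides and $H^1(f^*E(-2,-2))=0$ is enough for Hypothesis A.
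\end{rmk}

Our interest in these families comes from the search for rational sections. A rationally connected fibration over a curve has a section, by Graber, Harris and Starr \cite{GHS}. Over a surface there is a cohomological condition: if $X(K)\ne\emptyset$ then the \emph{elementary obstruction} vanishes, that is, $Y$ can be defined over $K$ \cite{CTS}. De Jong and Starr proposed that this is the only obstruction for rationally simply connected varieties; see \cite[\S1]{dJHS} and \cite[Principle 1.1]{Z}. Finding the right definition is part of the problem. The main general result has been the following.

\begin{thm}[{\cite[Corollary 1.1]{dJHS}}]\label{thm_dJHS}
Let $\mc X\to S$ be a morphism of smooth projective varieties over an algebraically closed field, with $S$ a surface. Assume that, away from finitely many points of $S$, the fibers are irreducible and there is a relatively ample line bundle. If the geometric generic fiber is rationally simply connected by chains of free lines and has a very twisting surface, then there is a rational section.
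\end{thm}

The fiber here has Picard number one, and the hypotheses on the model are a real restriction. For homogeneous spaces they can be removed by discriminant avoidance, and Zhu \cite{Z} treats all projective homogeneous spaces in this way. Starr \cite{S} and Starr and Xu \cite{SX} extend these results to other ground fields. Our main theorem involves only the generic fiber.

\begin{thmA}
(See Theorem~\ref{thm_main}.) Let $K$ be the function field of a surface over an algebraically closed field, and suppose $X$ carries a very free family of surfaces. Then $X(K)\neq\emptyset$ if and only if the elementary obstruction vanishes.
\end{thmA}

The same holds for $K=\kappa(C)$, with $C$ a curve, whenever all smooth projective rationally connected varieties over $\kappa$ have points. The second theorem compares Setup~\ref{setup} with the conditions checked in \cite{dJHS}, \cite{dJS} and \cite{D}.

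\begin{thmB}
(See Theorem~\ref{thm_lines}.) Suppose $\bar X$ is rationally simply connected by chains of free lines, and has a very twisting surface whose section is a smoothing of a tree of free lines. Then $X$ carries a very free family of surfaces.
\end{thmB}

For such fibers, Theorem~\ref{thm_dJHS} therefore holds with no hypothesis on the model (Corollary~\ref{cor_lines}). The condition on the section is absent from \cite{dJHS}. It holds for their homogeneous spaces and for the surfaces built by DeLand \cite{D}. Section~\ref{sec_git} gives examples of every Picard number. We have not checked Setup~\ref{setup} for all of Zhu's homogeneous spaces.

Here is the idea of the proof of Theorem A. Write $K=\kappa(C)$. There is a section over $\bar\kappa$, but its conjugates may behave differently at the bad fibers, and need not lie in one family. We regard them as a single section over a disjoint union of copies of $C$. We join these copies by vertical rational curves and smooth the result in a pencil $C_a$. The section deforms to $C_a$ without changing near the bad fibers, and moves there in a rationally connected family defined over $\kappa(a)$. Finally, $C$ is a reduced component of $C_\infty$, so we may specialize. Degenerating a multisection is the strategy of \cite{GHS}, and de Jong \cite{dJ} degenerates cyclic covers to a similar end. The use of the universal torsor follows \cite{Z}.

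\begin{notat}
We use the language of \cite[II and IV]{K}. A variety is called rationally connected if a smooth projective model is. For a section $y$ of a smooth family $\mc Y$ over a curve, $y^*T_{\mc Y}$ is the pullback of the \emph{relative} tangent bundle. If $\Gm$ acts on $\mc Y$ near a divisor $D$ of the base, then $\mc Y(D)$ is the twist of $\mc Y$ by $\OO(D)$. It equals $\mc Y$ away from $D$.
\end{notat}

\section{Preliminaries}

We use three known results.
\begin{enumerate}[(I)]
\item (\cite{GHS}, \cite[IV.6.10]{K}) A rationally connected fibration over a curve, over an algebraically closed field, has a Zariski dense set of sections. If the total space is smooth and projective and the base is $\PP^1$, there are sections with ample normal bundle.
\item (\cite[Theorem 1.2]{HX}) Suppose a proper dominant morphism from a variety to a smooth $\kappa$-curve has geometrically rationally connected generic fiber. Then the fiber over any $\kappa$-point contains a geometrically rationally connected $\kappa$-subvariety.
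\item (\cite[Theorem 1]{KST}) If a foliation on a smooth projective variety is regular and ample along a complete curve, then the leaf through a general point of the curve is algebraic and rationally connected.
\end{enumerate}

Sections of a smooth separated family over a flat proper family of curves form an algebraic space. Its relative tangent and obstruction spaces are $H^0$ and $H^1$ of $y^*T_{\mc Y}$. In the next two lemmas the ground field is algebraically closed.

\begin{lem}\label{lem_two}
Let $\mc V\to\Aff^1$ be smooth with $\mc V$ irreducible, and let $\mc W$ be a smooth family of rational sections. Suppose that, for some member and some $s\ne s'$, evaluation $\mc W\dashrightarrow\mc V_s\times\mc V_{s'}$ is a submersion at that member. Then $\mc V$ and its general fiber are rationally connected.
\end{lem}

\begin{proof}
The map $\mc W\times\Aff^2\dashrightarrow\mc V\times\mc V$ is dominant, which gives the first claim. On a smooth projective model of $\mc V\to\PP^1$, the normal bundle of a general member has sections with arbitrary values at two points. It is therefore ample, and (III) applies to the fibration.
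\end{proof}

Let $y$ be a section of a smooth family $\mc Y$ over a proper nodal curve $\Gamma$. Let $b_1,\dots,b_r$ be smooth points, with local coordinates $u_i$. Blow up $\Gamma\times\Aff^r$ along the loci $\{b_i\}\times\{\eps_i=0\}$. The central fiber is a comb with handle $\Gamma$. Pull back $\mc Y$, twisting it if we wish by a divisor disjoint from the handle. Extend $y$ over the teeth so that $T_{\mc Y}$ is globally generated on each, and let $v_i$ be the derivative of the $i$th tooth at its node. The following is a form of the smoothing lemma of \cite[\S2]{GHS}.

\begin{lem}\label{lem_comb}
If the polar parts $v_i/u_i$ span $H^1(\Gamma,y^*T_{\mc Y})$, the space of pairs $(\eps,\text{section})$ is smooth at the comb. If $(\Gamma,b_i,\mc Y)$ varies in a family, this space is smooth over the base. If the polar parts still span when any one is omitted, some deformation of the comb has $d\eps_i\ne0$ for all $i$.
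\end{lem}

\begin{proof}
The comb and its handle have the same $H^1$. Near a node the family is $u_iu_i'=\eps_i$, and the term $v_iu_i'$ of the section becomes $\eps_iv_i/u_i$ on the handle. So the derivative of the obstruction map in $\eps_i$ is the class of $v_i/u_i$. All three statements follow.
\end{proof}

We also need a version of N\'eron's smoothening process.

\begin{lem}\label{lem_model}
Let $A$ be a discrete valuation ring with uniformizer $\varpi$. Let $V$ be a smooth variety over its fraction field, $x$ a rational point, and $\Lambda\subset T_xV$ a lattice. For $m\gg0$ there is a smooth separated $A$-model $V_m$ in which $x$ extends to a section with normal bundle $\varpi^m\Lambda$. If $h:(V,x)\dashrightarrow(V',x')$ is regular at $x$ and $dh(\Lambda)\subset\Lambda'$, then for $m\gg0$ the map $V_m\dashrightarrow V'_m$ is regular along the section.
\end{lem}

\begin{proof}
Write a neighborhood of $x$ as $\{\eta=\Psi(\xi,\eta),\ \delta\ne0\}$. Here $x$ is the origin, $\Psi$ is polynomial of order at least two, $\delta(0)=1$, and $\xi$ is dual to a basis of $\Lambda$. Rescale all coordinates by $\varpi^m$. The equations become integral, and reduce to $\eta=0$ and $\delta=1$. Glue this smooth $A$-scheme to $V$. Each coordinate of $h$ has the form $P/Q$, where $Q(0)=1$ and $P$ is an integral linear form in $\xi$ plus terms of higher order. After rescaling it is regular along the section.
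\end{proof}

\section{The Space of Paths}\label{sec_paths}

In this section and the next we are in Setup~\ref{setup}, and $Y$ is defined over $K$. The class $\beta$ of the curves in $N_X$ is a cocharacter of $T$, defined over $K$ by Hypothesis B. We let $\Gm$ act through $\beta$, with the sign for which these curves lift to sections of $Y(\infty)$ over $\PP^1$. A \emph{$\beta$-curve} in a $T$-variety $V$ is a section of $V(\infty)$. Let $N$ be the variety of $\beta$-curves in $Y$ which lift members of $N_X$. By ampleness, the map $N\to Y\times Y$, $n\mapsto(n(0),n(1))$, is smooth.

We first turn Hypothesis A into the existence of relatively very free curves, in the sense of \cite{D}.

\begin{lem}\label{lem_paths}
There are a smooth, geometrically rationally connected $K$-variety $M$ with a $T$-action, and an equivariant rational map $e:M\times\Aff^1\dashrightarrow Y$, with the following properties.
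\begin{enumerate}[(i)]
\item A dense open $M^0\subset M$ is a $T$-torsor over $M_X$, and $e$ is regular on $M^0\times\Aff^1$. The tangent space at a point over $m\in M_X$ is $H^0(m^*E)$, and $de_s$ is evaluation at $s$.
\item There is a $\beta$-curve $\phi$ in $M_{\bar K}$ with $\phi^*T_M$ ample such that, for general $(s,s')$, the map $e_{s,s'}=(e_s,e_{s'})$ is regular and smooth along $\phi$, its relative tangent bundle $W$ is ample on $\phi$, and $e_s\phi\in N$.
\end{enumerate}
\end{lem}

A curve as in (ii) will be called \emph{good}. This is an open condition.

\begin{proof}
Embed $X$ in a projective space, so that points of $M_X$ are tuples of binary forms. Resolve the closure of $M_X$ in the projective space of tuples. Let $M'\supset M_X$ be the open set where the tuple does not vanish at $s=0,1$. Evaluation $M'\times\Aff^1\dashrightarrow X$ is regular outside codimension two. So the pullback of $Y$ is isomorphic to $M\times\Aff^1$, where $M\to M'$ is its restriction to $s=0$. The isomorphism is unique if normalized at $s=0$, hence defined over $K$. This defines $M$ and $e$, and (i) holds.

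A general surface $f$ gives a map $t\mapsto f(t,\cdot)$ from $\PP^1$ to the resolution. It lands in $M'$ because $f$ has no base point on $s=0,1$. Lift it to a $\beta$-curve $\phi$. By Hypothesis A, generic smoothness and Remark~\ref{rmk_tangent}, the restriction map
\[
H^0(\phi^*T_M)\longrightarrow H^0(\square,f^*E)
\]
is onto. As the sides are ample, any sections of $f^*E$ on the sides $s=0,1$ extend to $\square$. Hence $e_{0,1}$ is smooth along $\phi$. The sections on $\square$ which vanish on these two sides form $W_{\phi(0)}\oplus W_{\phi(1)}$, and they lift to $H^0(\phi^*W)$. Thus $\phi^*W$ is ample, and so is $\phi^*T_M$. These properties are open in $(s,s')$, which gives (ii). The image of $\phi$ in $M'$ is very free, so $M'$ and $M$ are rationally connected.
\end{proof}

By Hypothesis C, the fibers of $n\mapsto n(0)$ on $N$ are geometrically irreducible over a dense $T$-invariant open set $Y'\subset Y$. For $x\in Y'$, let $Ch_k(x)$ be the space of chains $n_1,\dots,n_k\in N$ with $n_1(0)=x$ and $n_i(1)=n_{i+1}(0)\in Y'$. It is irreducible, and the end point map $Ch_k(x)\to Y$ is smooth. The argument below goes back to Koll\'ar \cite{K2}.

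\begin{lem}\label{lem_chains}
For some $k$, and all $x$ in a dense open $Y^1\subset Y'$, the map $Ch_k(x)\to Y$ has geometrically irreducible generic fiber.
\end{lem}

\begin{proof}
We may take $x$ to be a geometric generic point, and work over its field. First, the curves of $N$ meet every prime divisor of $Y$. Indeed, a divisor that they miss is $T$-invariant, so it is cut out by a semi-invariant $h$ with nontrivial character. Then $d\log h$ is a nonzero map $n^*E\to\OO$, against ampleness. Second, $Y$ is simply connected. Over $\mathbb C$ this holds because $\pi_1(X)=1$ and $\pi_2(X)=H_2(X,\mathbb Z)$ maps onto $\pi_1(T)=\mathrm{Hom}(\Pic X,\mathbb Z)$.

Let $Y_k\to Y$ be the normalization of $Y$ in the algebraic closure of its function field in that of $Ch_k(x)$, and let $d_k$ be its degree. For a geometric generic point $y$, the variety $N^y=\{n:n(1)=y\}$ is irreducible, and smooth over $Y$ by $n\mapsto n(0)$. The fiber of $Ch_{k+1}(x)$ over $y$ has as many components as the normal scheme $Y_k\times_YN^y$. So $d_{k+1}\le d_k$. When equality holds, this scheme is a disjoint union of copies of $N^y$, and $Y_k$ is \'etale over the image of $N^y$. That image would meet any component of the branch divisor, by the first remark. So $Y_k\to Y$ is \'etale by purity, and $d_k=1$.
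\end{proof}

Let $M^1\subset M^0$ be the dense $K$-open set of points $\mu$ which lie on a good curve and have $e_s(\mu)\in Y^1$ for general $s$.

\begin{prop}\label{prop_vertical}
Let $D=z_1+\dots+z_q$ be a reduced divisor on $\Aff^1_K$. Let $\mu_j\in M^1(\bar K)$ be permuted by the Galois group as the $z_j$ are. Then there exist an integer $l$, a section $w$ of $M(l\infty)$ over $\PP^1_{\bar K}$ with $w(z_j)=\mu_j$, and a $K$-variety $\mc V$, smooth over $\Aff^1$, with the following properties for general $(s,s')$.
\begin{enumerate}[(i)]
\item The points of $\mc V_s$ are sections $v$ of $Y(l\infty)$ with $v(z_j)=e_s(\mu_j)$ and $H^1(v^*T_Y(-D))=0$.
\item The variety $\mc V_s$ is geometrically irreducible and rationally connected, and contains $e_sw$.
\item The map $e_{s,s'}$ is regular and smooth along $w$, and $H^1(w^*T_M(-D))=H^1(w^*W(-D))=0$.
\end{enumerate}
\end{prop}

\begin{proof}
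Blow up $\PP^1\times\Aff^1_\eps$ $k$ times, each time where the strict transform $\mc D$ of $D\times\Aff^1$ meets the central fiber. That fiber becomes a handle carrying $q$ chains of length $k$. If $F_i$ is the sum of their $i$th links, then $\mc L=k\mc D+\sum\binom i2F_i$ has degree $0$ on the handle and $1$ on each link. For $\eps\ne0$ identify $\OO(\mc L)$ with $\OO(l\infty)$, where $l=kq$. Trivialize $\OO(\mc L)$ along $\mc D$ by a power of $\eps$ times the standard trivialization. The power is the same for all $j$.

Let $\mc H$ be the scheme of triples $(\eps,s,v)$, where $v$ is a section of $Y(\mc L)$ over the fiber at $\eps$, with values $e_s(\mu_j)$ on $\mc D$ and $H^1(v^*T_Y(-\mc D))=0$. It is smooth over $\Aff^2$, and over $\eps\ne0$ it is a product $\mc H_1\times\Gm$. For $\eps=0$ and $s$ generic, consider the sections which are constant on the handle and restrict to chains in $Ch_k(e_s\mu_j)$. They lie in $\mc H$, since a bundle that is trivial on the handle and ample on the links has no $H^1$ after twisting by $-\mc D$. They form the fiber product of these chain spaces over $Y$, which is geometrically irreducible by Lemma~\ref{lem_chains}. The component of $\mc H_{\overline{K(s)}}$ containing them is therefore defined over $K(s)$. It determines a component $\mc V$ of $\mc H_1$ with geometrically irreducible generic fiber.

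Now join each $\mu_j$ to one general point of $M$ by a general chain of $k$ good curves. This is a section of $M(\mc L)$ over the central fiber. The vanishing just noted holds for $T_M$ and for $W$. So the section deforms, with fixed values on $\mc D$, to a section $w$ which satisfies (iii) and has $e_sw\in\mc V_s$. By (iii), the deformations of $w$ fixing the $\mu_j$ map submersively to $\mc V_s\times\mc V_{s'}$. Lemma~\ref{lem_two} completes the proof of (ii).
\end{proof}

\section{The Geometric Construction}\label{sec_geom}

\begin{thm}\label{thm_main}
Let $C$ be a smooth, projective, geometrically connected curve over any field $\kappa$, and put $K=\kappa(C)$. Suppose $X$ carries a very free family of surfaces and its elementary obstruction vanishes. Then there is a projective, geometrically rationally connected $\kappa$-variety $R$ such that, for every extension $\kappa_1/\kappa$,
\[
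R(\kappa_1)\ne\emptyset\ \Longrightarrow\ X(\kappa_1(C))\ne\emptyset.
\]
\end{thm}

Theorem A follows from (I), on taking $\kappa$ to be the function field of a curve. We prove the theorem in a sequence of steps. We work over $\bar\kappa$ and keep track of the action of $\mathrm{Gal}(\bar\kappa/\kappa)$.

\medskip\noindent\emph{Step 1: Conjugate sections and their models.}
By (I), there is a point $\mu\in M^1(\kappa'(C))$ for some finite extension $\kappa'=\kappa[z]/(p)$. If $\kappa'=\kappa$ we are done, so assume $q=\deg p\ge2$. Let $z_j$ be the roots of $p$ and $\mu_j$ the conjugates of $\mu$. Apply Proposition~\ref{prop_vertical} to get $l$, $w$ and $\mc V$.

Spread out $Y$, $M$, $N$, the action, the map $e$ and a family of good curves over a dense $\kappa$-open set $C^\circ=C\setminus Z_0$. We may assume that the properties established above hold in all fibers, and that the $\mu_j$ are sections of $M^1$.

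Split the bundle $\mu^*E$ on $\PP^1_{\kappa'(C)}$ as $\bigoplus\OO(a_i)$, where $a_i\ge1$. Then $T_\mu M$ consists of tuples of polynomials in $s$ of degrees at most $a_i$. At a point $c$ of $C_{\kappa'}$ over $Z_0$, let $\Lambda$ be the lattice of tuples with integral coefficients. Over the local ring of $C_{\kappa'}\times\Aff^1$ along $c\times\Aff^1$, let $\Lambda'$ be the standard lattice in $T_{e_s(\mu)}Y$. Apply Lemma~\ref{lem_model} to $e$ and spread out. For a dense open $O\subset\Aff^1_\kappa$, we obtain smooth models
\[
\mc M_j\to C,\qquad \mc Y_j\to C\times O
\]
which extend the given ones over $C^\circ$ and are permuted by the Galois group. Each $\mu_j$ is a section of $\mc M_j$, and $e$ is regular along $\mu_j\times O$. At every point of $C$ the differential $de_s$ is evaluation of sections of an ample bundle. Hence $e_{s,s'}$ is smooth along all of $\mu_j$ for $s\ne s'$. Put $V_j=\mu_j^*T_{\mc M_j}$ and $W_j=\mu_j^*W$.

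\medskip\noindent\emph{Step 2: Teeth.}
Choose a reduced $\kappa$-divisor $B\subset C^\circ$ of large degree, so that
\begin{equation}\label{eq_B}
H^1(C,V_j(B))=H^1(C,W_j(B))=0
\end{equation}
for general $(s,s')$. For each $b\in B$ and each $j$, choose a general good curve $\phi_{b,j}$ through $\mu_j(b)$. Its tangent vector is general, since $T_M$ is ample on it. A nonzero section of $V_j^\vee\otimes K_C$ has boundedly many zeros. So if $\deg B$ is large, the polar parts given by these vectors span $H^1(C,V_j)$, even when one is omitted.

\medskip\noindent\emph{Step 3: A surface through the conjugates.}
Fix $s_0\in O(\kappa)$, general with respect to all the choices so far, and put $\sigma_j=e_{s_0}(\mu_j)$. By Proposition~\ref{prop_vertical} and (I), there is a point $v\in\mc V_{s_0}(\bar\kappa(C))$. It is a rational section of $Y(l\infty)$ over $C\times\PP^1$, equal to $\sigma_j$ along $C\times z_j$.

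Choose a finite Galois stable set $Z\supset Z_0\cup B$ with the following properties. Outside $Z$, the variety $\mc V_{s_0}$ spreads out with irreducible fibers $\mc V_{s_0,c}$, and $v$ is a section. At each $c\notin Z$, the curve $w$ has a specialization $w_c$ with the properties listed in Proposition~\ref{prop_vertical}, for $s=s_0$ and $s'$ general.

\medskip\noindent\emph{Step 4: The pencil.}
Choose a nonzero $g\in K$ which has simple poles and vanishes to high order on $Z$. Consider the pencil of curves
\[
C_a:\quad p(z)=a\,g\,z\qquad\text{in } C\times\PP^1,
\]
and let $\mc C\to\Aff^1$ be its total space. The curve $C_0$ is the nodal union of the $C\times z_j$ and the vertical lines over the poles of $g$. The general $C_a$ is smooth and connected. The curve $C_\infty$ contains $C\times0$ with multiplicity one.

Over $c\in Z$, the map $\mc C\to C\times\Aff^1$ is \'etale, with sheets $(c,z_j)$. Define $\mc M\to\mc C$ and $\mc Y\to\mc C\times O$ as follows. Over $C^\circ$, pull back $M$ and $Y$ and twist by $l\cdot\{z=\infty\}$. Near the sheet $(c,z_j)$ with $c\in Z_0$, pull back $\mc M_j$ and $\mc Y_j$. These families are smooth and Galois equivariant.

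The surface $v$ restricts to a \emph{regular} section of $\mc Y_{s_0}$ over $\mc C$, with constant value $\sigma_j(c)$ on each sheet $(c,z_j)$, $c\in Z$. Indeed, take affine coordinates on the model near $\sigma_j(c)$. On $v$ they are fractions $P/Q$ of polynomials in $z-z_j$ over $\bar\kappa(C)$, with $Q(0)=1$ and $P(0)$ regular at $c$. Near the sheet, $z-z_j$ is divisible by $g$. So the claim holds once $g$ vanishes to high enough order.

\medskip\noindent\emph{Step 5: A geometrically irreducible family of sections.}
Let $\mathbf B$ be the set of sheets $(b,z_j)$ with $b\in B$. Form the family of combs over $\Aff^1\times\Aff^{\mathbf B}$ as before Lemma~\ref{lem_comb}. Pull back $\mc M$ and $\mc Y$ and twist them by the strict transform of $\mathbf B$. Sections over a tooth are then $\beta$-curves. Let $\mc S^+$ be the space of tuples $(a,s,\eps,y)$, with $y$ a section of the twisted $\mc Y_s$, restricted to the open set where it is smooth over $\Aff^1\times O$.

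Over $(a,s,\eps)=(0,s_0,0)$, consider the following sections. On $C\times z_j$ take $\sigma_j$. On the vertical line over a pole $c$ take any member of $\mc V_{s_0,c}$. On the teeth take members of $N$ through the points $\sigma_j(b)$, whose polar parts span each $H^1(C,\sigma_j^*T_{\mc Y})$. The teeth $e_{s_0}\phi_{b,j}$ qualify, because $\sigma_j^*T_{\mc Y}$ is a quotient of $V_j$. Since $\sigma_j(b)\in Y'$, these sections form an irreducible, Galois stable family $\mc P$. The vertical lines contribute nothing to $H^1$, by Proposition~\ref{prop_vertical}(i). So $\mc P\subset\mc S^+$ by Lemma~\ref{lem_comb}.

Let $\mc S^+_0$ be the connected component of $\mc S^+$ containing $\mc P$. It is irreducible and Galois stable. By Step 4 we may attach the fixed teeth $e_{s_0}\phi_{b,j}$ to $v|_{C_a}$ for every $a$. At $a=0$ the result lies in $\mc P$. This gives a rational section of the smooth map $\mc S^+_0\to\Aff^1$. Its generic fiber is therefore geometrically irreducible.

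\medskip\noindent\emph{Step 6: The family is rationally connected.}
The $\mu_j$, the $w_c$ and the $\phi_{b,j}$ form a section $r_0$ of the twisted $\mc M$ over the central comb, with $e_{s_0}r_0\in\mc P$. By Step 2 and Lemma~\ref{lem_comb}, its deformation space $\mc R$ is smooth over $\Aff^1$, and no coordinate of $\eps$ vanishes identically on $\mc R$. We have a rational map
\[
\mc R\times O\dashrightarrow\mc S^+_0,\qquad (r,s)\mapsto e_sr.
\]
Over $\eps\in\Gm^{\mathbf B}$ all our families are constant in $\eps$. So this dense part of $\mc S_0^+$ is $\mc S\times\Gm^{\mathbf B}$, where $\mc S$ is a Galois stable space of sections of $\mc Y_s(\mathbf B)$ over the curves $C_a$. Its geometric generic fiber $\mc S_a$ is irreducible.

Let $(a,\eps,r)$ be a geometric generic point of $\mc R$. We claim that
\begin{equation}\label{eq_vanish}
H^1(C_a,r^*T_{\mc M})=H^1(C_a,r^*W)=0
\end{equation}
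for general $(s,s')$. Let $U$ be either bundle. As in \cite[II.7.10]{K}, twist it by the exceptional divisor $F$ of the family of combs. This changes nothing when $\eps\in\Gm^{\mathbf B}$. On the central comb, restrict $U(F)$ to the curves $C\times z_j$. The restriction has no $H^1$, by \eqref{eq_B}. The kernel is a sum of bundles $U(-2)$ on the teeth and $U(-\sum z_j)$ on the vertical lines. These have no $H^1$, by goodness and Proposition~\ref{prop_vertical}(iii). Semicontinuity gives \eqref{eq_vanish}.

By \eqref{eq_vanish}, the deformations of $r$ over $C_a$ map submersively to $\mc S_{a,s}\times\mc S_{a,s'}$. Lemma~\ref{lem_two} shows that $\mc S_a$ is rationally connected.

\medskip\noindent\emph{Step 7: Specialization.}
Let $\mc X\to C$ be any projective model of $X$. A point of $\mc S_a$ gives a lift of $C_a$ to a curve in $\mc X\times\PP^1$. Let $H\subset\mathrm{Hilb}(\mc X\times\PP^1)\times\PP^1_a$ be the closure of the image of a dense open subset of $\mc S$. It is defined over $\kappa$, and its geometric generic fiber over $\PP^1_a$ is rationally connected. By (II), its fiber over $\infty$ contains a projective, geometrically rationally connected $\kappa$-variety $R$.

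A $\kappa_1$-point of $R$ is a subscheme of $(\mc X\times\PP^1)_{\kappa_1}$ which is a limit of such lifts. Specialization of cycles commutes with proper pushforward, so its cycle pushes forward to $[C_\infty]$. As $C\times0$ has multiplicity one, exactly one component dominates it, and does so birationally. This component is a point of $X(\kappa_1(C))$. \qed

\section{Application: Varieties Covered by Lines}

\begin{sit}\label{sit_lines}
Suppose $\Pic\bar X=\mathbb ZL$ with $L$ ample, and call rational curves of degree one \emph{lines}. Let $F_1$ be the space of pointed free lines. Let $T_{ev}$ and $T_\Phi$ be its relative tangent bundles over $\bar X$ and over the space of lines. Assume:
\begin{enumerate}
\item The lines through a general point form an irreducible, rationally connected variety.
\item For some $k$, the chains of $k$ free lines joining two general points form an irreducible, rationally connected variety.
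\item There is a map $\tau:\PP^1\to F_1$ with $\tau^*T_{ev}$ ample and $\deg\tau^*T_\Phi\ge0$, whose image in $\bar X$ is a canonical free curve.
\end{enumerate}
\end{sit}

Conditions (1) and (2) are rational simple connectedness by chains of free lines. The word \emph{canonical} refers to \cite[\S3]{dJS}. Under (1), there is in each degree a unique component of the space of stable maps containing the trees of covers of free lines. It is Galois stable, and its members through a general point form an irreducible family. Trees of free curves from these components again lie in them.

\begin{thm}\label{thm_lines}
In Situation~\ref{sit_lines}, $X$ carries a very free family of surfaces.
\end{thm}

As in \cite{dJHS}, we use chains of ruled surfaces to connect points of a boundary stratum, and twisting surfaces to leave the stratum. We work over $\bar K$.

\subsection{From Relatively Free to Relatively Very Free Curves}

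Let $\pi:\Sigma\to Q$ be a smooth morphism of smooth varieties, with relative tangent bundle $T_\pi$. Call a rational curve $A$ in $\Sigma$ \emph{nef} if $T_\pi$ and $\pi^*T_Q$ are globally generated on it. Following \cite{D}, let $\Pos(A)$ be the largest ample subbundle of $T_\pi|_A$. Its fiber at a point consists of the values of sections which vanish at some other fixed point $a\in A$.

\begin{lem}\label{lem_pos}
Let $\Gamma$ be a chain of rational curves from $p$ to $p'$, with $\pi^*T_Q$ globally generated on each link. Let $A$ and $A'$ be nef curves through $p$ and $p'$. Suppose that
\[
H^0(\Gamma,T_\pi)\to T_{\pi,p}/\Pos(A)\ \oplus\ T_{\pi,p'}/\Pos(A')
\]
is onto. Then repeated gluing and deformation of these curves yields a nef curve on which $T_\pi$ is ample.
\end{lem}

\begin{proof}
If $\Gamma$ is a point, the two positive parts span $T_{\pi,p}$, and we smooth $A\cup A'$ as in \cite[\S3]{D}. Otherwise let $\Gamma_1$ be the first link, from $p$ to $p_1$. We absorb it into $A$ and use induction.

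The space $T_{\pi,p}$ is spanned by $\Pos(A)$ and $H^0(\Gamma_1,T_\pi)$. Since $A$ is nef, a general $x\in\Gamma_1$ lies on a nef deformation $A_x$ with the same property at $x$. A section of $T_\pi^\vee(-1)$ on $\Gamma_1$ kills $H^0(\Gamma_1,T_\pi)$. If it is nonzero, it is therefore nonzero on $\Pos(A_x)$ for general $x$. Attach $A$ at $p$, and many general teeth $A_x$. We draw two conclusions.

First, $H^0(\Gamma_1,T_\Sigma^\vee(-1))$ injects into $H^0(\Gamma_1,T_\pi^\vee(-1))$, and the tangent vectors at $x$ of deformations of $A_x$ span a space containing $\Pos(A_x)$. So the teeth give polar parts spanning $H^1(\Gamma_1,T_\Sigma(-p_1))$, even when one is omitted. By Lemma~\ref{lem_comb}, the comb has a smoothing $A_1$ through $p_1$, in a family with smooth total space.

Second, on that surface let $U\supset T_\pi$ be the bundle of sections with simple poles along the teeth $A_x$ and polar parts in $\Pos(A_x)$. Then $H^1(\Gamma_1,U(-1))=0$ by duality. On $A_x$, the bundle $U$ is an extension of $\Pos(A_x)(-1)$ by a trivial bundle. So $U$ is globally generated on every component of the comb. Hence $A_1$ is nef, and for $a\in A$ every section of $U(-a)$ on the comb deforms. The space $J$ of values of these sections at $p_1$ thus consists of limits of vectors in $\Pos(A_1)$.

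Let $\xi\in T_{\pi,p_1}$ and $\xi'\in T_{\pi,p'}$. Extend $\xi$ to a section $\tilde\xi$ of $U|_{\Gamma_1}$. Choose $u\in H^0(\Gamma,T_\pi)$ with $u(p)\equiv\tilde\xi(p)$ and $u(p')\equiv\xi'$ modulo the positive parts. Then $\tilde\xi-u$ extends to a section of $U(-a)$ on the comb, so $\xi-u(p_1)\in J$. Surjectivity is an open condition. The hypothesis therefore holds for $A_1$, $A'$ and the rest of the chain.
\end{proof}

\subsection{Sections and Scrolls}

Let $\Sigma_d$ be the space of stable maps to $\PP^1\times X$ of bidegree $(1,d)$ which consist of a very free section and of free lines in distinct fibers, none over $t=0,1$. It is smooth. Take $Y$ to be the complement of the zero section in $L^{-1}$, and put $Q=(Y\times Y)/\Gm$. The determinant of the pushforward of $L$ to $\PP^1$ is isomorphic to $\OO(d)$, uniquely up to a scalar, and agrees with $L$ over $t=0,1$. This defines $\pi:\Sigma_d\to Q$. The map $\pi$ is smooth, because $E$ is ample on the section and the lines follow its deformations. Since $T_Q$ is a quotient of $E\boxplus E$, it is globally generated on any curve whose two projections to $X$ are free or constant.

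A \emph{scroll} will be a family of lines over $\PP^1$, free over $t=0,1$, given by a very free curve in a resolution of the closure of the space of free lines. It is the projectivization of a rank two bundle $G$, with a map $G\setminus0\to Y$. A section $u$ of $G(d)$ with simple zeros gives a section of the scroll, together with the fibers over the zeros. If this curve lies in $\Sigma_d$, its image in $Q$ is $(u(0),u(1))$.

\begin{lem}\label{lem_scroll}
A section $\sigma$ of a scroll with $\sigma^2>0$ is very free in $X$.
\end{lem}

\begin{proof}
Deformations of the scroll which fix one fiber induce all deformations of a general fiber, and these generate its normal sheaf. So the cokernel of $T_\Phi|_\sigma\to T_X|_\sigma$, twisted by $\OO(-1)$, is generically generated by sections. Also $T_\Phi|_\sigma$ has degree $\sigma^2>0$.
\end{proof}

For $b$ as in the next lemma and any $m$, let $P_m$ parametrize a point of the canonical component of $\Sigma_b$ with $m$ further free lines attached. It is irreducible and immersed in $\Sigma_{b+m}$.

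\begin{lem}\label{lem_twist}
There is a $b$ such that, for all $m$, a general $p\in P_m$ lies on a nef curve $A$ with $T_{\pi,p}=\Pos(A)+T_{P_m/Q,p}$. Both projections of $\pi(A)$ to $X$ are canonical and very free.
\end{lem}

\begin{proof}
General canonical curves of large degree are very free, by (2). After passing to a cover and deforming, we may assume that $\tau$ and its image in $X$ are very free, and that $\tau^*T_{ev}(-1)$ is ample. Let $\sigma_0$ be the marked section of the resulting scroll, and replace it by a general $\sigma\in|\sigma_0+\text{fiber}|$. The bundle $\tau^*T_{ev}$ is the pushforward of the normal sheaf twisted by minus the section \cite[\S5]{D}. So it drops by $\OO(1)$ and stays ample. Now $\tau^*T_\Phi$ is ample too. If $b=\deg\sigma$, then $G(b)$ is ample, because $\sigma$ is ample on the scroll.

A general pencil $\langle u,u'\rangle$ in $|\sigma|$ lies in $\Sigma_b$. Its irreducible members are very free by Lemma~\ref{lem_scroll}, and the others consist of a general member of $|\sigma_0|$ and a general fiber. The pencil is nef. Indeed, deform $u$ with $u(0),u(1)$ fixed. The scroll follows with its fibers over $0,1$ fixed, as $\tau^*T_{ev}$ is ample. Then $u'$ follows with $u'(0),u'(1)$ fixed, as $G(b)$ is ample. So $T_\pi$ is generated by sections at one point of the pencil, hence everywhere.

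Take a general deformation of a degree $b$ cover of the pencil. Its value at $t=0$ traces a general canonical curve of degree $b$, which lifts to a deformation of $\tau$. The same then holds at general $t$. Attach these families of lines at $m$ general values of $t$, to get a curve $A$ in $P_m$. On $A$, the bundle $T_{P_m/Q}$ is filtered by copies of $\tau^*T_{ev}$, the relative tangent bundle of $\Sigma_b$, and a trivial bundle for the attaching points. So it is globally generated, and $A$ deforms through a general point of $P_m$. The normal bundle of $P_m$ on $A$ is a sum of copies of $\tau^*T_\Phi$, hence ample. Its sections vanishing at a point lift to such sections of $T_\pi$, so $\Pos(A)$ maps onto it.
\end{proof}

\begin{lem}\label{lem_link}
For $m\gg0$, general points $p,p'\in P_m$ are joined by a chain $\Gamma$ in $\Sigma_{b+m}$ such that the image of $H^0(\Gamma,T_\pi)$ in $T_{\pi,p}\oplus T_{\pi,p'}$ contains $T_{P_m/Q,p}\oplus T_{P_m/Q,p'}$. Each link of $\pi(\Gamma)$ projects to points or free lines in $X$.
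\end{lem}

\begin{proof}
Let $y_0,y_k$ be general canonical curves of degree $b$. Take a resolution of the closure of the space of chains in (2), and pull it back along $(y_0,y_k):\PP^1\to X\times X$. The total space is smooth by Bertini's theorem. By (I) it has a section with ample normal bundle, and we take a general such section. This is a very free curve in the space of chains. It gives very free curves $y_0,\dots,y_k$, and scrolls $G_i$ containing $y_{i-1}$ and $y_i$. These follow every deformation of $(y_0,y_k)$ fixed at $t=0,1$, with the chains over $t=0,1$ fixed.

Let $d=b+m$ be large. Lift $y_i$ to $Y$ and multiply it by a general binary form, to get $u_i$ of degree $d$. We regard $u_i$ as a section of both $G_i(d)$ and $G_{i+1}(d)$. Choose a general section $u_i'$ of $G_i(d)$, and take the pencils $\langle u_{i-1},u_i'\rangle$ and $\langle u_i',u_i\rangle$. They lie in $\Sigma_d$. For it is a condition of codimension at least two to have a multiple zero, or a zero over $0$, $1$ or a non-free line. Moreover, the members whose section has nonpositive self-intersection have large codimension, and Lemma~\ref{lem_scroll} applies to the rest.

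The two points of $\Sigma_d$ given by $u_i$ differ only in the lines attached at certain general points of $X$. By (1), we can join them by moving each line along a very free curve in the space of lines through its attaching point. The map $\pi$ is constant on this link. In the same way we join $u_0$ and $u_k$ to points $p$ and $p'$ with general lines attached. This is $\Gamma$.

Now deform $p$ and $p'$ independently in their fibers over $Q$. The scrolls follow as above. The remaining $u_i$ and $u_i'$ follow with fixed values at $t=0,1$, since $d$ is large. The other links follow their end points. So $\Gamma$ deforms with $\pi\circ\Gamma$ fixed, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_lines}]
By Lemmas~\ref{lem_twist}, \ref{lem_link} and~\ref{lem_pos}, there is a curve $\phi:\PP^1\to\Sigma_d$ with $\phi^*T_\pi$ ample. The two projections of $\pi\phi$ to $X$ come from gluing canonical free curves, some of them very free. So they are canonical and very free. A general deformation of $\phi$ has irreducible members at $s=0,1$. It defines a map $f:\PP^1\times\PP^1\dashrightarrow\bar X$, regular along $\square$, with canonical ample sides.

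A quadrilateral near $f|_\square$ is the same as a curve in $Q$ near $\pi\phi$, together with points of $\Sigma_d$ over its values at $s=0,1$. Since $H^1(\phi^*T_\pi(-2))=0$, all such data near ours come from deformations of $\phi$. This is Hypothesis A. Hypotheses B and C hold for canonical components.
\end{proof}

\begin{cor}\label{cor_lines}
Let $K$ be the function field of a surface over an algebraically closed field, and let $X$ be a smooth projective $K$-variety as in Situation~\ref{sit_lines}. Then $X(K)\ne\emptyset$ if and only if $L$ comes from a line bundle on $X$.
\end{cor}

Situation~\ref{sit_lines} is verified in \cite[\S\S6--7]{D} for general complete intersections of dimension at least three in $\PP^n$ with $\sum d_i^2\le n$. It is verified in \cite{dJHS} for projective homogeneous spaces of Picard number one. On the latter every rational curve is canonical, since the spaces of stable maps are irreducible \cite{KP}.

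\section{Application: Higher Picard Number}\label{sec_git}

\begin{prop}
Let $H=\prod\mathrm{GL}(d_i)$ act linearly on $V$ over $\mathbb Q$, with a central cocharacter $\lambda$ whose weights are all positive. Suppose an open set $V^\circ$, whose complement has codimension at least two, is an $H$-torsor over a projective variety $X_0$. Then any twist $X$ of $X_{0,K}$ by a torsor under a connected group of automorphisms carries a very free family of surfaces.
\end{prop}

\begin{proof}
Here $Y=V^\circ/[H,H]$. A map to $X_0$ is an $H$-bundle $P$ with a section of $V^\circ_P$, and the pullback of $E$ is a quotient of $V_P$. On $\PP^1\times\PP^1$, let $P$ be a tuple of simple bundles of ranks $d_i$. Twist it by $\lambda(\OO(m,m))$ with $m\gg0$. Then $V_P(-1,-1)$ is globally generated, and $H^1(V_P)=H^1(V_P(-\square))=0$. A general section lies in $V_P^\circ$ along $\square$, and the sides are ample.

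Let $\mathfrak s$ be the Lie algebra of $[H,H]$. Since $\square$ is anticanonical, $H^2(\mathfrak s_P(-\square))$ is dual to $H^0(\mathfrak s_P)=0$. So every deformation of $P|_\square$ with fixed determinants extends to the surface. The section then extends too. This is Hypothesis A.

The stack of $H$-bundles on $\PP^1$ with given degrees is irreducible. Over its open part where $H^1(V_P(-1))=0$, the sections form a vector bundle, and those with a given value at $0$ in a given framing form an affine bundle. This gives Hypothesis C, and shows that $N_X$ and $M_X$ are defined over $\mathbb Q$ for $X_0$. A connected group preserves them, so Hypothesis B holds for $X$.
\end{proof}

This includes all smooth projective toric varieties and all quiver flag varieties. For twisted Grassmannians, Theorem A recovers de Jong's theorem \cite{dJ} that period equals index.

\end{document}
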